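\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\pf}{{\mathfrak p}}
\newcommand{\nf}{{\mathfrak n}}
\newcommand{\af}{{\mathfrak a}}
\newcommand{\bs}{\backslash}
\newcommand{\One}{\mathbf 1}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Ad}{Ad}
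\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\unip}{\mathrm{unip}}
\newcommand{\cell}{\mathrm{cell}}

\begin{document}

\title[A Cheeger--M\"uller theorem in arbitrary rank]
{A Cheeger--M\"uller theorem for arithmetic quotients of arbitrary rank and a Jacquet--Langlands correspondence for torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that analytic torsion equals Reidemeister torsion on the non-compact arithmetic quotients attached to $\GL(n)$, for flat bundles of any weight which are cuspidal at two primes. A version of the theorem holds for every semisimple group. We deduce an exact numerical Jacquet--Langlands correspondence for torsion between $\GL(n)$ and division algebras. We also obtain results for trivial coefficients. Along almost all levels in a fixed congruence class $0$ mod $N_0$, the normalized Reidemeister torsion of the principal congruence subgroups of $\SL(n,\Z)$ converges to the $L^2$-torsion if $n\ge5$, and is asymptotically at most the $L^2$-torsion if $n=3,4$.
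\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider a closed Riemannian manifold $M$ and a flat bundle over $M$, with a Hermitian metric that is flat on the determinant line. Write $\Delta_j$ for the Laplacian on $j$-forms with values in this bundle, and put
\begin{equation}\label{theta}
\theta(t):=\frac12\sum_j(-1)^jj\Tr\left(e^{-t\Delta_j}\right).
\end{equation}
The analytic torsion $T$ of Ray and Singer \cite{RS} is given by
\begin{equation}\label{def-T}
\log T:=\frac{d}{ds}\left(\frac1{\Gamma(s)}\int_0^\infty(\theta(t)-\theta(\infty))\,t^{s-1}dt\right)\Big|_{s=0}.
\end{equation}
By the Cheeger--M\"uller theorem \cite{Ch,Mu1,Mu2,BZ}, $T$ equals the Reidemeister torsion $R$, formed with the $L^2$-metric on harmonic forms. If the bundle is the complexification of a local system $L$ of lattices of covolume one, then
\begin{equation}\label{R-int}
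R=\prod_j\left(\frac{\Reg^j}{|H^j(M,L)_\tors|}\right)^{(-1)^j},
\end{equation}
where the regulator $\Reg^j$ is the covolume of the free part of $H^j(M,L)$. For acyclic bundles the covolume of $L$ plays no role.

The identity $T=R$ is what allows automorphic forms to say something about torsion in the cohomology of a cocompact arithmetic group. Bergeron and Venkatesh \cite{BV} combined it with the approximation of $L^2$-torsion to prove exponential growth. Calegari and Venkatesh \cite{CV} combined it with the Jacquet--Langlands correspondence to compare the torsion of different arithmetic hyperbolic $3$-manifolds.

For non-cocompact groups, Matz and M\"uller defined a regularized analytic torsion through Arthur's trace formula \cite{MzM1}. They proved that it approximates the $L^2$-torsion for principal congruence subgroups of $\SL(n,\Z)$ and strongly acyclic coefficients \cite{MzM2}, and later for other groups \cite{MzM3}. Two problems were left open. One is the topological meaning of this invariant. The other is the case of trivial coefficients. To our knowledge, analytic and Reidemeister torsion of non-compact arithmetic quotients have been compared exactly only in $\Q$-rank one. We refer to Calegari and Venkatesh \cite{CV}, Pfaff \cite{Pf}, and M\"uller and Rochon \cite{MR1,MR2}, who build on \cite{ARS}; see also \cite{Ra,Be} for asymptotic results. These methods rest on an explicit analysis of the cusps. In this paper we prove an exact comparison in arbitrary $\Q$-rank by a different method.

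Let $G$ be a connected semisimple group over a number field $F$, and put $G_\infty=G(F\otimes\R)$. We also allow $G=\GL(n)$ over $\Q$, in which case $G_\infty$ is the group of real matrices of determinant $\pm1$. Let $K_\infty\subset G_\infty$ be a maximal compact subgroup and $\widetilde X=G_\infty/K_\infty$. Fix an irreducible finite dimensional representation $\tau$ of $G_\infty$, with an admissible inner product. It may be trivial. For a neat open compact subgroup $K\subset G(\A_f)$ put
\[
Y_K:=G(F)\bs(\widetilde X\times G(\A_f))/K.
\]
By a representation $\sigma$ of $K$ we always mean a continuous, finite dimensional, unitary one. Then $\tau\otimes\sigma$ defines a flat Hermitian bundle over $Y_K$. Working with these bundles amounts to splitting the forms on the congruence coverings of $Y_K$ into isotypic parts.

Let $v$ be a finite place. A representation of an open compact subgroup $K_v\subset G(F_v)$ is called \emph{cuspidal} if it has no non-zero vector fixed by $K_v\cap U$, whenever $U$ is the unipotent radical of a proper parabolic subgroup of $G(F_v)$. This holds if it induces compactly to a supercuspidal representation. For a finite set $S$ of finite places, we call an open compact subgroup $K^S\subset G(\A_f^S)$ \emph{small} if it lies in a principal congruence subgroup whose level is a rational integer $N_0\ge3$ prime to $S$. Then $K_SK^S$ is neat for every open compact subgroup $K_S$ of $G(F_S)$.

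Suppose that $\sigma=\otimes_v\sigma_v$ is cuspidal at some place. We shall see that the heat operators are then of trace class, and that the $L^2$-harmonic forms represent the cohomology of $Y_K$. So \eqref{theta} defines a function $\theta(t,\sigma)$. Since no Eisenstein series occur, the trace here is the regularized trace of \cite{MzM1}. Moreover, a compact core of $Y_K$ has a Reidemeister torsion $R(\sigma)$, which we form with the $L^2$-metric of the complete manifold.

\begin{theo}\label{theo-main}
Let $G$ be $\GL(n)$ over $\Q$, or $\PGL(n)$ over a number field. Let $S$ consist of two finite places, let $K=\prod_vK_v$ with $K^S$ small, and let $\sigma=\otimes_v\sigma_v$ be a representation of $K$ which is cuspidal at both places of $S$. Then the function differentiated in \eqref{def-T} is holomorphic at $s=0$, and the resulting analytic torsion satisfies
\[
T(\sigma)=R(\sigma).
\]
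\end{theo}

This is a special case of a theorem about all groups. For a representation $\sigma_v$ of $K_v$, let $e(K_v,\sigma_v)\in C_c^\infty(G(F_v))$ be the function $\vol(K_v)^{-1}\tr\sigma_v$, extended by zero.

\begin{theo}\label{theo-general}
Let $v$ be a finite place, let $K^v$ be small, and let $\sigma^v$ be a representation of $K^v$ which is cuspidal at some place. Let $(K_{v,i},\sigma_{v,i})$ be finitely many pairs as above and let $n_i\in\Z$. Assume that the orbital integrals of $\sum_in_ie(K_{v,i},\sigma_{v,i})$ over the non-trivial unipotent classes of $G(F_v)$ vanish. Then \eqref{def-T} is defined for the function $\sum_in_i\theta(t,\sigma_{v,i}\otimes\sigma^v)$, and its value is
\[
\sum_in_i\log R(\sigma_{v,i}\otimes\sigma^v).
\]
\end{theo}

If $G$ is simply connected, the hypothesis is met by the alternating sum over the parahoric levels at $v$, that is, by Kottwitz's Euler--Poincar\'e function \cite[Theorem 2]{Ko}.

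\begin{remark}
One cuspidal place is not enough in Theorem \ref{theo-main}. Take $G=\GL(2)$ and $\tau$ trivial, and let $\sigma$ come from an irreducible cuspidal representation of $\GL(2,\F_p)$. Poincar\'e duality shows that $T(\sigma)=1$ and that $R(\sigma)^2$ is the torsion of the boundary. Each boundary circle contributes $\prod_{a=1}^{p-1}|1-e^{2\pi ia/p}|=p$.
\end{remark}

Our first application concerns functoriality. Let $D$ be a central division algebra of degree $n$ over $F$, ramified at $r$ real places. Put $G=\PGL(n)$ and $G'=D^\times/F^\times$. We exclude the case where $n=2$ and $F$ is totally real. Let $\tau$ be an irreducible algebraic representation of the common complexification of $G_\infty$ and $G'_\infty$, and use the trace form to define the metrics on both sides. Let $S$ be a set of at least two finite places which contains the finite places where $D$ ramifies. For $v\in S$ choose pairs $(K_v,\sigma_v)$ in $G(F_v)$ and $(K'_v,\sigma'_v)$ in $G'(F_v)$ whose compact inductions are irreducible, supercuspidal, and matched by the local Jacquet--Langlands correspondence. Every supercuspidal representation of $G(F_v)$ arises from such a choice \cite{BK,SS}. Outside $S$ use the same small group and the same representation on both sides. We obtain a non-compact manifold $Y_K$ and a closed manifold $Y'_{K'}$, with representations $\sigma$ and $\sigma'$.

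\begin{theo}\label{theo-JL}
Put $\epsilon=(-1)^{nr/2}$. The Reidemeister torsions of $Y_K$ and $Y'_{K'}$ satisfy
\[
R(\sigma)=R(\sigma')^\epsilon.
\]
If $\rk G_\infty-\rk K_\infty\ge2$, in particular if $n\ge5$, then $T(\sigma)=R(\sigma)=1$.
\end{theo}

For $n=2$, comparisons of this kind are the subject of \cite{CV}, where the local types are Steinberg. For $n=4$, $F=\Q$ and $r=1$, the theorem relates congruence subgroups of $\PGL(4,\Q)$ to closed hyperbolic $5$-manifolds. For $n=3$ it takes the following form.

\begin{cor}\label{cor-GL3}
Let $n=3$ and $F=\Q$, and assume that $\tau$ is not self-dual. Let $E$ be a number field over which all the representations are defined, and let $L$ and $L'$ be local systems of $\cO_E$-lattices in $\tau\otimes\sigma$ and $\tau\otimes\sigma'$. Then $H^j(Y_K,L)=0$ for $j\ne3$, and
\[
|H^3(Y_K,L)|=\prod_j|H^j(Y'_{K'},L')|^{(-1)^{j+1}},
\]
all groups being finite.
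\end{cor}

Our second application concerns trivial coefficients, with no twist. Let $n\ge3$, let $\Gamma(N)\subset\SL(n,\Z)$ be the principal congruence subgroup, and put $X(N)=\Gamma(N)\bs\widetilde X$. Fix $N_0\ge3$ and a triangulation of a compact core of $X(N_0)$. For $N_0\mid N$ lift it to $X(N)$, let $\Reg^j(N)$ be the covolume of the free part of $H^j(\Gamma(N),\Z)$ in the harmonic cochains, and put
\[
R_N:=\prod_j\left(\frac{\Reg^j(N)}{|H^j(\Gamma(N),\Z)_\tors|}\right)^{(-1)^j}.
\]
Let $t^{(2)}_{\widetilde X}$ be the $L^2$-analytic torsion per unit volume for trivial coefficients. It is positive for $n=3,4$ and zero for $n\ge5$ \cite[Proposition 5.2]{BV}.

\begin{theo}\label{theo-trivial}
Let $N$ run through a sequence of multiples of $N_0$ whose number of distinct prime factors tends to infinity. Then
\[
\lim\frac{\log R_N}{\vol(X(N))}=t^{(2)}_{\widetilde X}=0\quad\text{if }n\ge5,
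\qquad
\limsup\frac{\log R_N}{\vol(X(N))}\le t^{(2)}_{\widetilde X}\quad\text{if }n=3,4.
\]
For $n=3,4$, convergence to $t^{(2)}_{\widetilde X}$ is equivalent to the condition \eqref{small-ev} on the small eigenvalues of cusp forms.
\end{theo}

Such a sequence can have density one among the multiples of $N_0$. The limit for $n\ge5$ is not a formal consequence of the approximation of spectra, because approximation of determinants fails in general \cite{Ka}. The inequality for $n=3,4$ is akin to L\^e's bound for $3$-manifolds \cite{Le}, and \eqref{small-ev} is the counterpart of a condition in \cite{BSV}. The individual torsion groups $H_j(\Gamma(N),\Z)_\tors$ with $j\le n-2$ were bounded in \cite{ABFG}.

\begin{remark}
Three things are not proved here. We give no exact formula in the presence of continuous spectrum. Theorem \ref{theo-JL} compares orders and regulators, and not Hecke eigenvalues. Finally, we cannot verify \eqref{small-ev}, so exponential growth of torsion with trivial coefficients remains open.
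\end{remark}

Here is the idea of the proof of Theorem \ref{theo-general}. We exhaust $Y_K$ by compact manifolds $Y_r$ and apply the Cheeger--M\"uller theorem with boundary. The boundary term tends to zero, and the contribution of large times converges because $\sigma$ is cuspidal. The difficulty lies at small times. The boundary of $Y_r$ collapses along nilmanifolds on several scales, and the limit $r\to\infty$ does not commute with the regularization at $t=0$. We do not compute the resulting anomaly. We view it as a function of the representation at $v$, and hence as a distribution on $G(F_v)$. An estimate shows that it is supported on the unipotent set. It is invariant under conjugation, although the truncation is not, because Reidemeister torsion is a topological invariant. It is therefore a combination of unipotent orbital integrals. Letting the level at $v$ tend to infinity, we find that the trivial class has coefficient zero.

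The use of two special places is modeled on the simple trace formula \cite{DKV}, and the argument by invariance recalls Arthur's treatment of the unipotent terms of the trace formula \cite{Ar2}. The analysis of the identity term on an exhaustion follows L\"uck and Schick \cite{LS}.

Section \ref{sec-prel} constructs the exhaustion, and section \ref{sec-heat} estimates heat kernels in the cusps. In section \ref{sec-trunc} we pass to the limit in the Cheeger--M\"uller theorem for $Y_r$. Section \ref{sec-unip} isolates the unipotent contribution, and section \ref{sec-proof} proves Theorems \ref{theo-main} and \ref{theo-general}. The applications occupy sections \ref{sec-JL} and \ref{sec-trivial}.

\section{Preliminaries}\label{sec-prel}

We may assume that $G$ has proper rational parabolic subgroups, since otherwise $Y_K$ is closed. Fix a neat group $K$ and write $Y=Y_K$. The letters $C$ and $c$ denote positive constants which may change from line to line. They may depend on $G$, $\tau$ and $K$, but not on $\sigma$ or on the parameters $r,s,t$, unless this is indicated.

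The components of $Y$ are manifolds $\Gamma\bs\widetilde X$ with $\Gamma=G(F)\cap g_fKg_f^{-1}$. We regard $\Gamma$ as a subgroup of $K$ through $\gamma\mapsto g_f^{-1}\gamma g_f$. Formulas involving $\Gamma$ are to be read on each component. Let $\pf$ be the tangent space of $\widetilde X$ at the base point. A $j$-form with values in $\tau\otimes\sigma$ is a function
\[
\omega\colon G_\infty\to\Lambda^j\pf^*\otimes V_\tau\otimes V_\sigma,\qquad \omega(\gamma g)=\sigma(\gamma)\omega(g)\quad(\gamma\in\Gamma),
\]
which is $K_\infty$-equivariant on the right.

We say that a representation $\sigma$ of $K$ is \emph{cuspidal} if, on every component and for every proper rational parabolic subgroup $P$ with unipotent radical $U_P$, the group $\Gamma\cap U_P$ has no non-zero fixed vector. This is the case if $\sigma$ is cuspidal at one place, because $U_P(F)$ is dense in $U_P(\A_f)$.

\begin{lem}\label{lem-exh}
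There exist a smooth proper function $\varphi\colon Y\to[0,\infty)$ and $r_0>0$ with the following properties.
\begin{enumerate}
\item On $\{\varphi\ge r_0-1\}$ we have $|d\varphi|\ge c$, and each covariant derivative of $d\varphi$, including $d\varphi$ itself, is bounded.
\item On every Siegel set, $c|\log a|-C\le\varphi\le C|\log a|+C$, where $a$ is the split component.
\item If $\varphi'$ is obtained from the corresponding function for a larger or a conjugate level, by pull back or by right translation, then $\{\varphi'\le r\}$ and $\{\varphi\le r\}$ are isotopic in $Y$ for large $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Restrict scalars to $\Q$ and use the notation of \cite{Ar1}. Thus $P_0$ is a minimal parabolic subgroup and $H_0\colon G(\A)\to\af_0^G$ is the Iwasawa projection. A simple root $\alpha$ determines a fundamental weight $\varpi_\alpha$ and a maximal parabolic subgroup $P_\alpha$. Choose a compactly supported, left $K$-invariant probability measure $\nu$ on $G(\A_f)$, and put $H(g)=\int H_0(gk)\,d\nu(k)$. Then $H-H_0$ is bounded. Define $Z\in\af_0^G$ by $\alpha(Z)=1$ for all simple $\alpha$, and put
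\[
h_{\alpha,\delta}(g)=\frac{\varpi_\alpha(H(\delta g))}{\varpi_\alpha(Z)}\quad(\delta\in P_\alpha(\Q)\bs G(\Q)),\qquad h=\max_{\alpha,\delta}h_{\alpha,\delta}.
\]
Locally, only finitely many $h_{\alpha,\delta}$ exceed a given number. On $\widetilde X$ they are fixed multiples of Busemann functions, up to additive constants. So their derivatives are bounded independently of $\delta$.

Let $g$ lie in an adelic Siegel set. If $\delta\in P_0(\Q)wP_0(\Q)$, then $\varpi_\alpha(H(\delta g))\le\varpi_\alpha(wH(g))+C$; see \cite[Chapter 3]{LW}. The difference $\varpi_\alpha-w^{-1}\varpi_\alpha$ is a non-negative combination of simple roots, and it involves $\alpha$ if $\delta\notin P_\alpha$. Hence
\begin{equation}\label{reduction}
h_{\alpha,\delta}(g)\le h_{\alpha,1}(g)-c\,\alpha(H(g))+C\qquad(\delta\notin P_\alpha(\Q)).
\end{equation}
Suppose that $h_{\alpha,\delta}(g)\ge h(g)-2$. Then $h_{\alpha,1}(g)\ge h(g)-C$, while $h_{\beta,1}(g)\le h(g)$ for all $\beta$. We have $\alpha=a\varpi_\alpha-\sum_{\beta\ne\alpha}a_\beta\varpi_\beta$ with $a>0$ and $a_\beta\ge0$. It follows that $\alpha(H(g))\ge h(g)-C$. If $h(g)$ is large, \eqref{reduction} now forces $\delta\in P_\alpha(\Q)$.

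Choose a smooth convex function $\psi$ which vanishes exactly on $(-\infty,-1]$ and has $\psi(0)=1$. Define $\varphi$ by
\[
\sum_{\alpha,\delta}\psi(h_{\alpha,\delta}-\varphi)=1.
\]
Then $\varphi$ descends to $Y$, and $h\le\varphi\le h+1$. This gives (2) and properness. Since $\psi'\ge\psi$ on $(-\infty,0]$, we have $\sum\psi'(h_{\alpha,\delta}-\varphi)\ge1$, so $\varphi$ is smooth. Near a point of the Siegel set where $h$ is large, only the terms with $\delta=1$ occur. Implicit differentiation then bounds all derivatives, and shows that $d\varphi$ is a convex combination of the $dh_{\alpha,1}$. So $\varphi$ has derivative $1$ along the curve which multiplies the split component by $\exp(sZ)$. This proves (1).

The function $\varphi'$ in (3) comes from another measure $\nu$, and has derivative $1$ along the same curve. Hence the convex combinations of $\varphi$ and $\varphi'$ are proper and have no large critical values. This proves (3). Finally we add a constant to make $\varphi\ge0$.
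\end{proof}

For $r\ge r_0$ put $Y_r=\{\varphi\le r\}$, and put $Y_\infty=Y$. The $Y_r$ with $r<\infty$ are mutually isotopic deformation retracts of $Y$. They are the compact cores of the introduction. Let $\beta(x)$ be the volume of the ball of radius $1$ about $x$ in $Y$.

\begin{lem}\label{lem-count}
\begin{enumerate}
\item We have $\#\{\gamma\in\Gamma\colon d(x,\gamma x)\le\varrho\}\le Ce^{C\varrho}\beta(x)^{-1}$, and $\beta(x)^{-1}\le Ce^{C\varphi(x)}$.
\item We have $\vol\{\varphi\ge s\}\le Ce^{-cs}$, and $\int_{\varphi\le s}\beta(x)^{-1}dx\le C(1+s)^C$.
\item There are finitely many proper rational parabolic subgroups $P$, and finite generating sets $\Sigma_P$ of $\Gamma\cap U_P$, with the following property. Every point of $\Gamma\bs\widetilde X$ has a representative $g\in G_\infty$ such that, for one of these $P$,
\[
\|\Ad(g^{-1})\log u\|\le Ce^{-c\varphi(g)}\qquad(u\in\Sigma_P).
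\]
\end{enumerate}
\end{lem}

\begin{proof}
Every point of the unit ball about $x$ in $Y$ has at least $\#\{\gamma\colon d(x,\gamma x)\le\varrho\}$ preimages in the ball of radius $\varrho+1$ in $\widetilde X$. This gives the first bound in (1). The second follows from the Bishop--Gromov inequality, as $x$ has distance at most $C(1+\varphi(x))$ from a base point.

Cover $Y$ by finitely many Siegel sets. The first bound in (2) follows by integrating in Iwasawa coordinates. A Siegel set lies within bounded distance of its split component. So $\{\varphi\le s\}$ is covered by $C(1+s)^C$ balls of radius $1/2$, and each of them contributes at most $1$ to the integral. For (3), choose a simple root $\alpha$ with $\alpha(\log a)\ge c\varphi(g)-C$, and let $P$ be the corresponding maximal parabolic subgroup.
\end{proof}

\section{Heat kernels}\label{sec-heat}

Let $\widetilde X_r\subset\widetilde X$ be the preimage of $Y_r$. By Lemma \ref{lem-exh} these manifolds with boundary have bounded geometry, uniformly in $r_0\le r\le\infty$. Let $H^{j,r}_t$ be the heat kernel on $\tau$-valued $j$-forms on $\widetilde X_r$, with absolute boundary conditions. We use three standard consequences of finite propagation speed and local elliptic theory; see \cite{CGT}, \cite[\S2]{LS} and, for twisted coefficients, \cite{Wa}. Throughout this section $0<t\le1$.
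\begin{itemize}
\item[(H1)] For each $k$, $\|\nabla_x^kH_t^{j,r}(x,y)\|\le C_kt^{-C_k}e^{-c\,d(x,y)^2/t}$.
\item[(H2)] If $d(x,\partial\widetilde X_r)\ge\varrho\ge1$, then $\|H_t^{j,r}(x,y)-H_t^{j,\infty}(x,y)\|\le Ce^{-c\varrho^2/t}$.
\item[(H3)] Let $Q$ be a smooth bundle endomorphism supported in a ball of radius $1$. Then $\int\tr(Q(x)H_t^{j,r}(x,x))dx$ has an asymptotic expansion in powers of $t^{1/2}$. Its coefficients and remainders are bounded in terms of the derivatives of $Q$, uniformly in $r$ and in the ball.
\end{itemize}

Let $\Delta_{j,r}(\sigma)$ be the Laplacian on $Y_r$ with coefficients in $\tau\otimes\sigma$ and absolute boundary conditions. We omit $r$ if $r=\infty$. The pointwise trace of its heat kernel at $x=gK_\infty$ is
\begin{equation}\label{density}
k^j_r(t,x,\sigma)=\sum_{\gamma\in\Gamma}\tr H_t^{j,r}(g,\gamma g)\,\tr\sigma(\gamma).
\end{equation}
It is non-negative and additive in $\sigma$. By (H1) and Lemma \ref{lem-count},
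\begin{equation}\label{gauss-sum}
\sum_{\gamma\colon d(x,\gamma x)\ge\varrho}\|H_t^{j,r}(g,\gamma g)\|\le Ct^{-C}e^{-c\varrho^2/t}\beta(x)^{-1}\qquad(\varrho\ge0).
\end{equation}
The next result is a quantitative form of the classical decay of cusp forms, valid up to the boundary. We write $|\sigma(K)|$ for the order of the image of $\sigma$.

\begin{prop}\label{prop-decay}
If $\sigma$ is cuspidal, then for all $r_0\le r\le\infty$ and $x\in Y_r$,
\[
k_r^j(t,x,\sigma)\le C\dim(\sigma)\,|\sigma(K)|^C\,t^{-C}e^{-\varphi(x)}.
\]
\end{prop}

\begin{proof}
By \eqref{gauss-sum} we may assume that $\varphi(x)$ is large. Take $g$ and $P$ as in Lemma \ref{lem-count}(3). The average of a vector $w$ over the finite group $\sigma(\Gamma\cap U_P)$ is zero. Each element of this group is a product of at most $|\sigma(K)|$ generators. Hence
\[
\|w\|\le|\sigma(K)|\max_{u\in\Sigma_P}\|(\sigma(u)-1)w\|.
\]
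Let $\omega$ be a smooth form on $Y_r$. Applying this inequality $k$ times, we find $u_1,\dots,u_k\in\Sigma_P$ such that
\[
\|\omega(g)\|\le|\sigma(K)|^k\,\|(\sigma(u_1)-1)\cdots(\sigma(u_k)-1)\omega(g)\|.
\]
Put $Z_i=\Ad(g^{-1})\log u_i$. Near $x$, extend the lift of $\omega$ across $\partial\widetilde X_r$. By bounded geometry this can be done so that the $C^k$-norm grows by a bounded factor. The vector on the right equals
\[
\int_{[0,1]^k}\frac{\partial^k}{\partial s_1\cdots\partial s_k}\,\omega(ge^{s_1Z_1}\cdots e^{s_kZ_k})\,ds,
\]
since the vertices of the cube are mapped into $\Gamma g$, where $\omega$ is equivariant. Thus
\[
\|\omega(g)\|\le C_k|\sigma(K)|^ke^{-ck\varphi(x)}\|\omega\|_{C^k},
\]
with the norm taken over the unit ball about $x$ in $\widetilde X_r$.

Now let $\omega$ be the heat kernel of $Y_r$ with second variable $x$, applied to a unit vector. By (H1) and Lemma \ref{lem-count}(1), its $C^k$-norm is at most $C_kt^{-C_k}e^{C\varphi(x)}$, where $C$ does not depend on $k$. It remains to choose $k$ with $ck\ge C+1$.
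\end{proof}

In particular $e^{-t\Delta_j(\sigma)}$ is of trace class for cuspidal $\sigma$. By (H1), (H2) and dominated convergence,
\begin{equation}\label{trace-conv}
\lim_{r\to\infty}\Tr\left(e^{-t\Delta_{j,r}(\sigma)}\right)=\Tr\left(e^{-t\Delta_j(\sigma)}\right).
\end{equation}

We also need an estimate which is uniform in the level. Let $K_i\subset K$ be open normal subgroups of index $I_i$. Assume that each $\gamma\ne1$ in $\Gamma$ lies in only finitely many $K_i$, and that each unipotent $u\ne1$ in $\Gamma$ has order at least $c_uI_i^c$ in $K/K_i$, with $c_u>0$. Both conditions hold for principal congruence subgroups whose levels are rational integers tending to infinity, or powers of a fixed prime ideal. Fix a representation $\sigma_0$ of $K$. We call $(\sigma_i)_{i\ge1}$ a \emph{regular sequence} if $\sigma_i$ is a cuspidal subrepresentation of $\sigma_0\otimes\C[K/K_i]$ and $\dim\sigma_i\sim I_i\dim\sigma_0$. Then
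\begin{equation}\label{char-conv}
\frac{\tr\sigma_i(\gamma)}{\dim\sigma_i}\to0\qquad(\gamma\in\Gamma,\ \gamma\ne1).
\end{equation}
Constants may depend on the sequence, but not on $i$.

\begin{prop}\label{prop-uniform}
For a regular sequence, and for all $s\ge0$ and $r_0\le r\le\infty$,
\[
\int_{Y_r\cap\{\varphi\ge s\}}k_r^j(t,x,\sigma_i)\,dx\le CI_i\,t^{-C}e^{-cs}.
\]
\end{prop}

\begin{proof}
It is enough to treat the shell $s\le\varphi\le s+1$. By Proposition \ref{prop-decay} its contribution is at most $CI_i^Ct^{-C}e^{-s}$. This suffices if $I_i\le e^{\varepsilon s}$, for a small fixed $\varepsilon>0$.

Suppose that $I_i>e^{\varepsilon s}$. By positivity we may replace $\sigma_i$ by $\sigma_0\otimes\C[K/K_i]$. Then \eqref{density} is at most $CI_i$ times the sum of $\|H_t^{j,r}(g,\gamma g)\|$ over $\Gamma_i=\Gamma\cap K_i$. Take $g$ and $1\ne u\in\Sigma_P$ as in Lemma \ref{lem-count}(3). There are $m\ge ce^{cs}$ powers of $u$ which move $x$ by at most $1$ and are distinct modulo $\Gamma_i$. Multiplying the elements of $\Gamma_i$ on the right by these powers, we get
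\[
\#\{\gamma\in\Gamma_i\colon d(x,\gamma x)\le\varrho\}\le m^{-1}\#\{\gamma\in\Gamma\colon d(x,\gamma x)\le\varrho+1\}.
\]
So the sum over $\Gamma_i$ is at most $Ct^{-C}e^{-cs}\beta(x)^{-1}$. Now apply Lemma \ref{lem-count}(2).
\end{proof}

\section{Analytic torsion of the truncated manifolds}\label{sec-trunc}

Let $\theta_r(t,\sigma)$ be the function \eqref{theta} for $Y_r$. For a function $q$ on $(0,1]$ with an asymptotic expansion in powers of $t^{1/2}$, put
\[
\cM q:=\frac{d}{ds}\left(\frac1{\Gamma(s)}\int_0^1q(t)t^{s-1}dt\right)\Big|_{s=0}.
\]
If $q(t)=O(t)$, this is $\int_0^1q(t)\,dt/t$. For $r<\infty$, the logarithm of the analytic torsion of $Y_r$ is $A_r(\sigma)+B_r(\sigma)$, where
\[
A_r(\sigma)=\cM\theta_r(\cdot,\sigma),\qquad
B_r(\sigma)=\int_1^\infty(\theta_r(t,\sigma)-\theta_r(\infty,\sigma))\frac{dt}t+\Gamma'(1)\theta_r(\infty,\sigma).
\]
For cuspidal $\sigma$ the second formula also makes sense for $r=\infty$, and defines $B(\sigma)$.

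Let $R_r(\sigma)$ be the Reidemeister torsion of $Y_r$, formed with the $L^2(Y_r)$-metric on $\ker\Delta_{*,r}(\sigma)$. We use the Cheeger--M\"uller theorem of Br\"uning and Ma \cite{BM1}, \cite[Theorem 0.1]{BM2}. It applies to a compact manifold with boundary and a flat bundle whose metric is flat on the determinant line, and it requires no product structure. It states that the logarithms of the two torsions differ by the rank of the bundle times a boundary term. This term is a universal multiple of the Euler characteristic of the boundary, plus the integral over the boundary of a universal polynomial in the curvature and the second fundamental form. We have $\vol(\partial Y_r)\le Ce^{-cr}$ by Lemmas \ref{lem-exh} and \ref{lem-count}. Using the Gauss--Bonnet formula for the Euler characteristic, we obtain
\begin{equation}\label{BM}
\log R_r(\sigma)=A_r(\sigma)+B_r(\sigma)+O(\dim(\sigma)e^{-cr}).
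\end{equation}

\begin{lem}\label{lem-var}
For every $\sigma$,
\[
|\partial_rA_r(\sigma)|+|\partial_r\log R_r(\sigma)|\le C\dim(\sigma)e^{-cr}+C\sum_j\int_{r-1\le\varphi\le r}k_r^j(1,x,\sigma)\,dx.
\]
\end{lem}

\begin{proof}
Let $\chi\in C_c^\infty(-1,1)$ be equal to $1$ near $0$. For small $s$, the flow of the vector field $\chi(\varphi-r)\nabla\varphi/|\nabla\varphi|^2$ maps $Y_r$ onto $Y_{r+s}$ and preserves the normal direction at the boundary. Lift it to the flat bundle by parallel transport. Pulling back, we get a family of metrics on a fixed bundle over $Y_r$. The derivative of the $L^2$ inner product is $\langle Q\,\cdot,\cdot\rangle$, where $Q$ is a bundle endomorphism supported in $\{\varphi\ge r-1\}$. It acts trivially on $V_\sigma$, and it is bounded together with its derivatives, uniformly in $r$.

Put $q(t)=\sum_j(-1)^j\Tr(Qe^{-t\Delta_{j,r}(\sigma)})$. The variation formula of Ray and Singer (see \cite{RS}, \cite[\S4]{BM1}) says that $\partial_r\theta_r=\pm\frac12tq'(t)$, with a universal sign. Integration by parts gives
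\[
\partial_rA_r(\sigma)=\pm\tfrac12(q(1)-q_0),
\]
where $q_0$ is the constant term in the expansion of $q$ at $t=0$. The number $q_0$ is an integral of local densities of size $O(\dim\sigma)$ over the support of $Q$ and over $\partial Y_r$. So it is bounded by the first term on the right of our inequality, while $q(1)$ is bounded by the second.

A harmonic form $\omega$ minimizes the norm in its cohomology class. So the square of the norm of this class has derivative $\langle Q\omega,\omega\rangle$. Hence $\partial_r\log R_r(\sigma)=\frac12\sum_j(-1)^j\Tr(Q\Pi_{j,r})$, where $\Pi_{j,r}$ is the harmonic projection. Since $\Pi_{j,r}\le e^{-\Delta_{j,r}(\sigma)}$, this is also bounded by the second term.
\end{proof}

For cuspidal $\sigma$, Lemma \ref{lem-var} and Proposition \ref{prop-decay} show that the limit
\[
A(\sigma):=\lim_{r\to\infty}A_r(\sigma)
\]
exists.

\begin{prop}\label{prop-AB}
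Let $\sigma$ be cuspidal. Then $\ker\Delta_j(\sigma)$ maps isomorphically onto $H^j(Y,\tau\otimes\sigma)$, we have $R_r(\sigma)\to R(\sigma)$, and
\begin{equation}\label{AB}
\log R(\sigma)=A(\sigma)+B(\sigma).
\end{equation}
\end{prop}

\begin{proof}
Let $b_j=\dim H^j(Y,\tau\otimes\sigma)$. This is the dimension of $\ker\Delta_{j,r}(\sigma)$ for $r<\infty$. By \eqref{trace-conv} and the continuity theorem for Laplace transforms, the $k$-th eigenvalue of $\Delta_{j,r}(\sigma)$ tends to the $k$-th eigenvalue of $\Delta_j(\sigma)$. Hence $\dim\ker\Delta_j(\sigma)\ge b_j$.

On the other hand, an $L^2$-harmonic form lifts to a harmonic automorphic form on a covering which trivializes $\sigma$. Its constant term along $P$ takes values in the vectors fixed by $\Gamma\cap U_P$, so the lift is a cusp form. Harmonic cusp forms inject into cohomology, by a theorem of Borel \cite[Corollary 5.5]{Bo}. This proves the first assertion.

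It follows that the non-zero eigenvalues of $\Delta_{j,r}(\sigma)$ are at least some $\lambda_0=\lambda_0(\sigma)>0$ for large $r$. So $B_r(\sigma)\to B(\sigma)$ by dominated convergence.

Let $\omega\in\ker\Delta_j(\sigma)$ and let $\omega_r$ be its restriction to $Y_r$. As $\omega$ is closed, $\Pi_{j,r}\omega_r$ represents its class. The operators $e^{-\Delta_{j,r}(\sigma)}$ converge strongly to $e^{-\Delta_j(\sigma)}$, by finite propagation speed. Thus $\|e^{-\Delta_{j,r}(\sigma)}\omega_r\|\to\|\omega\|$. Since
\[
\|e^{-\Delta_{j,r}(\sigma)}\omega_r\|^2\le\|\Pi_{j,r}\omega_r\|^2+e^{-2\lambda_0}\left(\|\omega\|^2-\|\Pi_{j,r}\omega_r\|^2\right),
\]
we get $\|\Pi_{j,r}\omega_r\|\to\|\omega\|$. So the metrics on cohomology converge, and $R_r(\sigma)\to R(\sigma)$. Now let $r\to\infty$ in \eqref{BM}.
\end{proof}

Let $h^j_t=\tr H_t^{j,\infty}(x,x)$, which does not depend on $x$, and put $\theta^{(2)}(t)=\frac12\sum_j(-1)^jjh_t^j$.

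\begin{prop}\label{prop-limit}
For a regular sequence and $0<t\le1$,
\[
\frac{\Tr(e^{-t\Delta_j(\sigma_i)})}{\dim\sigma_i}\to\vol(Y)h_t^j,\qquad
\frac{A(\sigma_i)}{\dim\sigma_i}\to\vol(Y)\cM\theta^{(2)}.
\]
Moreover $|\log R(\sigma_i)-\log R_r(\sigma_i)|\le CI_ie^{-cr}$.
\end{prop}

\begin{proof}
The first limit follows from \eqref{density} and \eqref{char-conv} on compact subsets of $Y$, and from Proposition \ref{prop-uniform} outside them. Lemma \ref{lem-var} and Proposition \ref{prop-uniform} give the last assertion, and also
\begin{equation}\label{A-unif}
|A(\sigma_i)-A_r(\sigma_i)|\le CI_ie^{-cr}.
\end{equation}

Fix $r<\infty$, and let $\dim(\sigma)\theta^{(2)}_r(t)$ be the contribution of $\gamma=1$ to $\theta_r(t,\sigma)$. The injectivity radius of $Y$ is bounded below on $Y_r$. So the other terms contribute $O_r(\dim(\sigma)e^{-c_r/t})$, even after taking absolute values. By \eqref{char-conv} and dominated convergence, $A_r(\sigma_i)/\dim\sigma_i\to\cM\theta_r^{(2)}$. In view of \eqref{A-unif}, it remains to show that $\cM\theta_r^{(2)}\to\vol(Y)\cM\theta^{(2)}$ as $r\to\infty$.

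Choose a smooth function $\kappa(z,x)$ of $d(z,x)$, supported in $d(z,x)\le1$ and of integral one in each variable. Unfolding gives
\[
\theta_r^{(2)}(t)=\int_Yq_{r,z}(t)\,dz,\qquad
q_{r,z}(t)=\frac12\sum_j(-1)^jj\int_{\widetilde X_r}\kappa(z,x)\tr H_t^{j,r}(x,x)\,dx.
\]
By (H3), $\cM$ commutes with the integral over $Y$, and $\cM q_{r,z}$ is bounded uniformly in $r$ and $z$. By (H2) it tends to $\cM\theta^{(2)}$ for each $z$. As $Y$ has finite volume, the claim follows.
\end{proof}

\section{The unipotent contribution}\label{sec-unip}

Fix $v$, $K^v$ and $\sigma^v$ as in Theorem \ref{theo-general}. Constants may now depend on $\sigma^v$. For every pair $(K_v,\sigma_v)$, the representation $\sigma_v\otimes\sigma^v$ of $K_vK^v$ is cuspidal. Let $G_c$ be the union of the open compact subgroups of $G(F_v)$. It is open and invariant under conjugation, and it contains the set $\cU$ of unipotent elements. A distribution is a linear form on locally constant functions of compact support.

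\begin{lem}\label{lem-distr}
Let $\Phi$ be one of the functions $\theta(t,\cdot)$, $B$, $\log R$, $A$. There is a conjugation invariant distribution on $G_c$, again denoted by $\Phi$, such that
\[
\Phi(e(K_v,\sigma_v))=\Phi(\sigma_v\otimes\sigma^v)
\]
for all pairs $(K_v,\sigma_v)$.
\end{lem}

\begin{proof}
The first three functions are additive in $\sigma_v$. They do not change when $\sigma_v$ is induced to a larger open compact subgroup, since this replaces the bundle by its direct image under a finite covering. They do not change when $(K_v,\sigma_v)$ is conjugated by an element of $G(F_v)$, since right translation by this element is an isometry of manifolds and bundles. For $R$ we use Lemma \ref{lem-exh}(3) here. By \eqref{AB}, $A$ has the same three properties.

The irreducible characters form a basis of the locally constant class functions on $K_v$. So there is a unique $K_v$-invariant distribution $\Phi_{K_v}$ on $K_v$ with the required values. Let $K_v'\subset K_v$. The average of $e(K_v',\sigma_v)$ under conjugation by $K_v$ is the function attached to the induced representation. Hence $\Phi_{K_v}$ restricts to $\Phi_{K'_v}$. The intersection of two open compact subgroups is again one, so these distributions glue to a distribution on $G_c$. It is invariant by the third property.
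\end{proof}

Fix a faithful representation of $G$ over $F$, of dimension $n'$. Let $\Omega_l$ be the set of elements of $G_c$ whose characteristic polynomial is congruent to $(X-1)^{n'}$ modulo the $l$-th power of the maximal ideal of $F_v$. These sets are invariant, and open and closed in $G_c$. They decrease from $\Omega_0=G_c$ to $\bigcap_l\Omega_l=\cU$.

Now fix $K_v$, put $K=K_vK^v$, and normalize $\vol(K_v)=1$. Let $K_v(m)$ be the $m$-th principal congruence subgroup of $K_v$ with respect to a $K_v$-stable lattice. It is normal, of index at most $e^{Cm}$. It is contained in $\Omega_m$, and $\Omega_m\cap K_v$ is a union of cosets of $K_v(m)$. For a class function $f$ on $K_v$ we define $\theta_r(t,f)$ and $A_r(f)$ by linearity.

\begin{lem}\label{lem-nonunip}
Let $f$ be a class function on $K_v/K_v(m)$ with $|f|\le1$, supported in $\Omega_l\setminus\cU$. Then for $0<t\le1$ and $r_0\le r\le\infty$,
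\[|\theta_r(t,f)|\le C\exp\left(Cm-c(1+l)^2/t\right).
\]
\end{lem}

\begin{proof}
Let $\gamma\in\Gamma$ with $f(\gamma)\ne0$. We claim that
\begin{equation}\label{displ}
d(x,\gamma x)\ge c(1+l)\qquad(x\in\widetilde X).
\end{equation}
The left hand side is at least $c\log\Lambda$, where $\Lambda$ is the largest absolute value of a conjugate of an eigenvalue of $\gamma$. The eigenvalues are algebraic integers of bounded degree. They are not all roots of unity, because $\Gamma$ is neat and $\gamma$ is not unipotent. So $\Lambda\ge1+c$ by Kronecker's theorem. Moreover, some non-leading coefficient of the characteristic polynomial of $\gamma-1$ is a non-zero integer of $F$ which is divisible by the $l$-th power of the prime $v$. Taking its norm gives $\Lambda\ge ce^{cl}$. This proves \eqref{displ}.

On $\{\varphi\le s\}$ we use \eqref{density}, with $f(\gamma)\tr\sigma^v(\gamma)$ in place of $\tr\sigma(\gamma)$. By \eqref{gauss-sum}, \eqref{displ} and Lemma \ref{lem-count}(2), this part of $Y_r$ contributes at most
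\[
Ct^{-C}(1+s)^Ce^{-c(1+l)^2/t}.
\]
On $\{\varphi>s\}$ we expand $f$ in the irreducible characters of $K_v/K_v(m)$, whose coefficients have absolute value at most $1$, and apply Proposition \ref{prop-decay} to each of them. This part contributes at most $Ct^{-C}e^{Cm-s}$. Take $s=(1+l)^2/t$.
\end{proof}

For $f\in C_c^\infty(G_c)$ and $0<t\le1$ define
\begin{equation}\label{theta-prime}
\theta^*(t,f):=\sum_{l\ge0}\theta\left(t,f\One_{\Omega_l\setminus\Omega_{l+1}}\right).
\end{equation}
Every such $f$ is a finite sum of functions supported in open compact subgroups, and by invariance each summand may be replaced by a class function. If $f$ is a class function on $K_v/K_v(m)$, the $l$-th function in \eqref{theta-prime} is defined modulo $K_v(\max(m,l+1))$. So Lemma \ref{lem-nonunip} shows that the series converges, and that
\begin{equation}\label{star-small}
\theta^*(t,f)=O_f(e^{-c_f/t}),\qquad
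|\theta^*(t,\One_{K_v(m)})|\le Ce^{-cm^2/t}\quad\text{for large }m.
\end{equation}
For the second bound note that only the terms with $l\ge m$ occur. Put
\begin{equation}\label{def-unip}
\theta_\unip(t,f):=\theta(t,f)-\theta^*(t,f),\qquad
A_\unip(f):=A(f)-\int_0^1\theta^*(t,f)\frac{dt}t.
\end{equation}

\begin{prop}\label{prop-support}
The distributions $\theta_\unip(t,\cdot)$ and $A_\unip$ are invariant and supported on $\cU$.
\end{prop}

\begin{proof}
Invariance follows from Lemma \ref{lem-distr}, as the sets $\Omega_l$ are invariant. Let $f$ vanish on $\cU$. We may assume that it is a class function on some $K_v$. By compactness it vanishes on $\Omega_l$ for large $l$. So the sum \eqref{theta-prime} is finite and equals $\theta(t,f)$, which means that $\theta_\unip(t,f)=0$.

By Lemma \ref{lem-nonunip} with $l=0$ we have $\theta_r(t,f)=O_f(e^{-c/t})$, uniformly in $r$. Hence $A_r(f)=\int_0^1\theta_r(t,f)\,dt/t$. By \eqref{trace-conv} and dominated convergence, $A(f)=\int_0^1\theta(t,f)\,dt/t$. Thus $A_\unip(f)=0$.
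\end{proof}

\section{Proof of the main result}\label{sec-proof}

The group $G(F_v)$ has finitely many unipotent conjugacy classes $\cO$. Each carries an invariant measure $\mu_\cO$, which is a Radon measure on $G(F_v)$ by the theorem of Deligne and Ranga Rao \cite{RR}. These measures form a basis of the invariant distributions supported on $\cU$ \cite{HC}. We normalize $\mu_{\{1\}}(f)=f(1)$. By Proposition \ref{prop-support},
\begin{equation}\label{expansion}
\theta_\unip(t,\cdot)=\sum_\cO c_\cO(t)\mu_\cO,\qquad A_\unip=\sum_\cO a_\cO\mu_\cO.
\end{equation}
Keep the group $K_v$ of volume one, and put $w=\dim(\sigma^v)\vol(Y_{K_vK^v})$.

\begin{lem}\label{lem-identity}
We have $c_{\{1\}}(t)=w\,\theta^{(2)}(t)$ and $a_{\{1\}}=w\,\cM\theta^{(2)}$.
\end{lem}

\begin{proof}
Let $f_m=\One_{K_v(m)}$. For $\cO\ne\{1\}$ we have $\mu_\cO(f_m)\to\mu_\cO(\{1\})=0$. So \eqref{star-small}, \eqref{def-unip} and \eqref{expansion} give
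\[
c_{\{1\}}(t)=\lim_{m\to\infty}\theta(t,f_m),\qquad a_{\{1\}}=\lim_{m\to\infty}A(f_m).
\]
Now $[K_v:K_v(m)]f_m$ is the character of $\C[K_v/K_v(m)]$, and the representations $\C[K_v/K_v(m)]\otimes\sigma^v$ form a regular sequence. Apply Proposition \ref{prop-limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-general}]
Let $f=\sum_in_ie(K_{v,i},\sigma_{v,i})$. By hypothesis, only the trivial class contributes to \eqref{expansion}. Hence
\[
\theta(t,f)=wf(1)\theta^{(2)}(t)+\theta^*(t,f),\qquad
A(f)=wf(1)\cM\theta^{(2)}+\int_0^1\theta^*(t,f)\frac{dt}t.
\]
By the first equation and \eqref{star-small}, $\theta(t,f)$ has an expansion at $t=0$ without logarithms. So \eqref{def-T} is defined, and its value is $\cM\theta(\cdot,f)+B(f)$. Comparing the two equations gives $\cM\theta(\cdot,f)=A(f)$. The theorem now follows from \eqref{AB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-main}]
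Let $v\in S$ and $f=e(K_v,\sigma_v)$. The other place of $S$ makes $\sigma^v$ cuspidal. By Howe \cite{Ho}, each non-trivial unipotent orbital integral on $\GL(n,F_v)$, and hence on $\PGL(n,F_v)$, is a multiple of
\[
\int_{\mathbf K_v}\int_{U}f(k^{-1}uk)\,du\,dk.
\]
Here $U$ is the unipotent radical of a proper parabolic subgroup, and $\mathbf K_v$ is the standard maximal compact subgroup. The inner integral is a multiple of the dimension of the space of $(K_v\cap k^{-1}Uk)$-fixed vectors in $\sigma_v$, which is zero. So Theorem \ref{theo-general} applies.
\end{proof}

\section{The Jacquet--Langlands correspondence}\label{sec-JL}

For an admissible representation $\pi_\infty$ of $G_\infty$ put
\[
\vartheta(\pi_\infty):=\sum_j(-1)^jj\dim(\pi_\infty\otimes V_\tau\otimes\Lambda^j\pf^*)^{K_\infty}.
\]
Suppose that $\sigma$ is cuspidal or that $Y_K$ is closed. Let $\mathcal C$ be the Casimir element. Kuga's formula \cite[Chapter II]{BW} gives
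\begin{equation}\label{spectral}
\theta(t,\sigma)=\frac12\sum_\pi\dim(\pi_f\otimes\sigma)^K\,\vartheta(\pi_\infty)\,e^{-t(\tau(\mathcal C)-\pi_\infty(\mathcal C))},
\end{equation}
where $\pi$ runs over the cuspidal automorphic representations, with multiplicity.

We recall a computation of Moscovici and Stanton \cite{MS}. Let $\pi_\infty$ be induced from a representation $\xi\otimes e^\nu$ of a real parabolic subgroup with Langlands decomposition $M\exp(\af)\exp(\nf)$, and let $K_M=K_\infty\cap M$. As a $K_M$-module, $\pf\cong\af\oplus\pf_M\oplus\nf$, and $K_M$ acts trivially on $\af$. By Frobenius reciprocity, the polynomial $\sum_jz^j\dim(\pi_\infty\otimes V_\tau\otimes\Lambda^j\pf^*)^{K_\infty}$ has the factor $(1+z)^{\dim\af}$. Differentiating at $z=-1$, we see that $\vartheta(\pi_\infty)=0$ if $\dim\af\ge2$. If $\dim\af=1$, then
\begin{equation}\label{vartheta}
\vartheta(\pi_\infty)=-\sum_a(-1)^a\chi_M(\xi\otimes V_\tau\otimes\Lambda^a\nf^*),
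\end{equation}
where $\chi_M(W)=\sum_b(-1)^b\dim(W\otimes\Lambda^b\pf_M^*)^{K_M}$.

Now let $G$ be $\GL(n)$ or $\PGL(n)$, and put $\delta=\rk G_\infty-\rk K_\infty$. A cuspidal $\pi$ is generic. So $\pi_\infty$ is irreducibly induced from a product of characters and essentially square integrable representations of $\GL(2,\R)$. For this inducing datum $\dim\af\ge\delta$, with equality only if the number of $\GL(2,\R)$-blocks is as large as possible. Therefore
\begin{equation}\label{vanishing}
\theta(t,\sigma)=0\qquad\text{if $\delta\ge2$ and $\sigma$ is cuspidal}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo-JL}]
Our assumption on $n$ and $F$ means that $\delta\ge1$. For $v\in S$, Frobenius reciprocity shows that $\dim(\pi_v\otimes\sigma_v)^{K_v}$ is $1$ if $\pi_v$ is the contragredient of the representation induced by $\sigma_v$, and $0$ otherwise. The same holds for $G'$.

We use the global correspondence in the form proved in \cite{Ba,BR}. It is an injection $\pi'\mapsto\pi$ from the discrete spectrum of $G'$ to that of $G$. It is compatible with the local transfers, which preserve cuspidal supports and infinitesimal characters. Its image consists of those $\pi$ all of whose components transfer, and both spectra have multiplicity one. If $\pi'$ contributes to \eqref{spectral} for $G'$, then $\pi$ is supercuspidal at $S$, and hence cuspidal. So the $\pi'$ with $(\pi'_f\otimes\sigma')^{K'}\ne0$ correspond bijectively to the cuspidal $\pi$ with $(\pi_f\otimes\sigma)^K\ne0$ for which $\pi_\infty$ transfers. The dimensions of these two spaces agree, and so do the Casimir eigenvalues.

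A generic $\pi_\infty$ transfers exactly when its inducing datum has no character at any ramified real place. If it does not transfer, then $\dim\af\ge\delta+1\ge2$, and $\vartheta(\pi_\infty)=0$. If it does, then $\pi'_\infty$ is induced from the datum in which each of the $nr/2$ blocks $\xi_i$ at the ramified places is replaced by the corresponding representation $\xi_i'$ of $\mathbb H^\times$. The space $\af$ and the complexification of $\nf$ are unchanged. For a finite dimensional algebraic representation $W$ of $\GL(2,\C)$, the weights of the discrete series give
\[
\chi_{\SL^\pm(2,\R)}(\xi_i\otimes W)=-\dim(\xi_i'\otimes W)^{\SU(2)}.
\]
So $\vartheta(\pi_\infty)=\epsilon\,\vartheta(\pi'_\infty)$ by \eqref{vartheta}, both sides being zero if $\dim\af\ge2$.

We conclude that $\theta(t,\sigma)=\epsilon\,\theta(t,\sigma')$, and hence $T(\sigma)=T(\sigma')^\epsilon$. Apply Theorem \ref{theo-main} to $Y_K$, and the Cheeger--M\"uller theorem \cite{Mu2,BZ} to the closed manifold $Y'_{K'}$. The last assertion follows from \eqref{vanishing}.
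\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-GL3}]
The bundles $L\otimes_\Z\C$ and $L'\otimes_\Z\C$ are the sums of the conjugates of $\tau\otimes\sigma$ and $\tau\otimes\sigma'$ under the embeddings of $E$. The local correspondence is defined by a character identity, so Theorem \ref{theo-JL} applies to each conjugate. Since $\tau$ is not invariant under the Cartan involution, there are no $L^2$-harmonic forms \cite[II.6.12]{BW}. By Proposition \ref{prop-AB} all cohomology groups are therefore finite. In view of \eqref{R-int}, it remains to show that $H^j(Y_K,L)=0$ for $j\ne3$.

The groups $\Gamma$ have cohomological dimension $3$, and $\dim Y_K=5$ \cite{BS}. This settles $j>3$. By Poincar\'e duality it also gives $H_c^j(Y_K,L/\ell L)=0$ for $j\le1$ and every prime $\ell$.

Choose $p\in S$ with $p\ne\ell$, and let $P$ be a proper rational parabolic subgroup. The closure of $\Gamma\cap U_P$ in $K$ is the product of its local factors. The factor at $p$ is a pro-$p$ group with no fixed vector in $\sigma_p$, so it has none in $L/\ell L$. A nilpotent group which has no invariants in a finite module has no cohomology with values in it. By the Hochschild--Serre spectral sequence, $H^*(\Gamma\cap P,L/\ell L)=0$. The closed faces of the Borel--Serre boundary are classifying spaces of the groups $\Gamma\cap P$, so the boundary is acyclic. Hence $H^j(Y_K,L/\ell L)=H_c^j(Y_K,L/\ell L)=0$ for $j\le1$. It follows that the finite groups $H^j(Y_K,L)$ with $j\le2$ have no $\ell$-torsion for any $\ell$, and so they vanish.
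\end{proof}

\section{Trivial coefficients}\label{sec-trivial}

In this section we prove Theorem \ref{theo-trivial}. Let $G=\GL(n)$ over $\Q$ with $n\ge3$, and let $\tau$ be trivial. Let $K(N)\subset\GL(n,\widehat\Z)$ be the principal congruence subgroup, and put $K=K(N_0)$ and $I_N=[K:K(N)]$. The manifold $Y_{K(N)}$ is a union of copies of $X(N)$, of total volume $I_N\vol(Y)$. Write
\[
\C[K/K(N)]=\sigma_N\oplus\sigma_N^\perp,
\]
where $\sigma_N$ is the sum of the irreducible constituents which are cuspidal at two or more primes not dividing $N_0$. Both summands are defined over $\Q$. All limits are taken along the sequence in the theorem.

\begin{lem}\label{lem-planch}
We have $\dim\sigma_N^\perp=o(I_N)$. Thus $(\sigma_N)$ is a regular sequence.
\end{lem}

\begin{proof}
The regular representation of $K/K(N)$ is the tensor product of the local ones. So it is enough to show that, for large $p$ and all $k\ge1$, the cuspidal representations fill at least the fraction $1/(2n)$ of the regular representation of $\GL(n,\Z/p^k)$.

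For $k=1$ there are $(1+o(1))p^n/n$ of them, each of dimension $\prod_{i=1}^{n-1}(p^i-1)$. So the fraction tends to $1/n$. For $k\ge2$, restrict to the normal subgroup $1+p^{k-1}M_n(\F_p)$, whose characters are indexed by matrices through the trace form. A character which is trivial on the nilradical of a proper parabolic subalgebra comes from a matrix in that subalgebra. So a representation is cuspidal if it lies over a matrix with irreducible characteristic polynomial. The proportion of these matrices also tends to $1/n$.
\end{proof}

Since $n\ge3$, there are no $L^2$-harmonic forms on $\widetilde X$, and $h_t^j=O(t^{-c})$ as $t\to\infty$ \cite{Ol}. Thus
\[
t^{(2)}_{\widetilde X}=\cM\theta^{(2)}+\int_1^\infty\theta^{(2)}(t)\frac{dt}t.
\]
By Proposition \ref{prop-limit}, the spectral measure of $\Delta_j(\sigma_N)$, divided by $I_N\vol(Y)$, converges to that of $\widetilde X$. The convergence holds against every continuous function which is $O(e^{-\lambda/2})$. The limit has no atom at $0$, so
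\begin{equation}\label{betti}
\dim H^j(Y,\sigma_N)=o(I_N).
\end{equation}

\begin{prop}\label{prop-asymp}
We have
\[
\frac{\log R_N}{\vol(X(N))}=\frac{\log T(\sigma_N)}{I_N\vol(Y)}+o(1).
\]
\end{prop}

\begin{proof}
Use the given triangulation on every component of the core of $Y$. For a representation $\sigma$ of $K$ let $R_\cell(\sigma)$ be the Reidemeister torsion formed with the metric on harmonic cochains. Then $R_\cell(\sigma)^2$ is the alternating product of the numbers $\det'(d_j^*d_j)$, where $d_j$ is the coboundary operator and $\det'$ is the product of the non-zero eigenvalues. By \eqref{R-int}, the left hand side in the proposition equals
\[
\frac{\log R_\cell(\sigma_N)+\log R_\cell(\sigma_N^\perp)}{I_N\vol(Y)}.
\]

For $\sigma_N^\perp$, the operator $d_j^*d_j$ is the restriction to a rational subspace of an integer matrix of bounded norm. As in \cite{Lu}, $\det'(d_j^*d_j)$ is therefore a positive integer, and it is at most $C^{\dim\sigma_N^\perp}$. So $\log R_\cell(\sigma_N^\perp)=o(I_N)$.

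Fix $r<\infty$. Integration of harmonic forms over simplices, and the passage from cocycles to Whitney forms, are bounded by local estimates on $Y_r$ which do not depend on $\sigma$. So the cellular metric and the $L^2(Y_r)$-metric on cohomology agree up to a factor depending only on $r$. By \eqref{betti}, $\log R_\cell(\sigma_N)=\log R_r(\sigma_N)+o(I_N)$. By Proposition \ref{prop-limit}, $\log R_r(\sigma_N)=\log R(\sigma_N)+O(I_Ne^{-cr})$. Finally $R(\sigma_N)=T(\sigma_N)$, by Theorem \ref{theo-main} applied to each constituent. Since $r$ is arbitrary, the proposition follows.
\end{proof}

For $n\ge5$ we have $T(\sigma_N)=1$ by \eqref{vanishing}. This proves Theorem \ref{theo-trivial} in that case. From now on let $n=3$ or $4$, and write $\theta(t,\sigma_N)=\sum_\lambda m_N(\lambda)e^{-t\lambda}$.

\begin{lem}\label{lem-sign}
There is $\eta_0>0$, independent of $N$, such that $m_N(\lambda)\le0$ for $\lambda<\eta_0$.
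\end{lem}

\begin{proof}
Let $\pi$ be cuspidal with $\vartheta(\pi_\infty)\ne0$. Then $\pi_\infty$ is induced from $\xi\otimes e^\nu$, where $\xi$ is a discrete series representation and the parabolic subgroup has type $(2,1)$ or $(2,2)$. By Kostant's theorem we may replace $\sum_a(-1)^a\Lambda^a\nf^*$ in \eqref{vartheta} by $\sum_y(-1)^{l(y)}V_y$. Here $y$ runs over the permutations of the half sum $\rho$ of the positive roots which decrease in each block, $l(y)$ is the length of the permutation, and $V_y$ has highest weight $y-\rho$.

The number $\chi_M(\xi\otimes V_y)$ is zero unless the infinitesimal characters match. In that case it is $\le0$ for $n=3$ and $\ge0$ for $n=4$, and the eigenvalue attached to $\pi$ is
\[
\lambda=\langle y_\af,y_\af\rangle-\langle\nu,\nu\rangle,
\]
where $y_\af$ is the projection of $y$ to $\af^*$.

Suppose that $\nu$ is imaginary. Then a small $\lambda$ forces $y_\af=0$. For $n=3$ this means that $y=(1,-1;0)$ and $l(y)=1$. For $n=4$ the blocks are $(\frac32,-\frac32)$ and $(\frac12,-\frac12)$ in some order, and $l(y)=2$. In both cases \eqref{vartheta} gives $\vartheta(\pi_\infty)\le0$.

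If $\nu$ is not imaginary, unitarity forces $n=4$, two equal blocks in $\xi$, and $\nu=(s,s,-s,-s)$ with $s$ real. The bound of Luo, Rudnick and Sarnak, in the form \cite[Proposition 3.3]{MSp}, gives $|s|\le\frac12-\frac1{17}$. On the other hand $y_\af=(b,b,-b,-b)$ with $|b|\in\{\frac12,1\}$. So $\lambda$ is bounded away from zero.
\end{proof}

Put $E(\lambda)=\int_1^\infty e^{-t\lambda}dt/t$, and let $0<\eta<\eta_0$. By Lemma \ref{lem-sign} and \eqref{betti},
\[
B(\sigma_N)=\sum_\lambda m_N(\lambda)E(\max(\lambda,\eta))-\sum_{0<\lambda<\eta}|m_N(\lambda)|\,(E(\lambda)-E(\eta))+o(I_N).
\]
Divide by $I_N\vol(Y)$. The first sum has a limit as $N\to\infty$, by the convergence of the spectral measures, and this limit tends to $\int_1^\infty\theta^{(2)}(t)\,dt/t$ as $\eta\to0$. The second sum is non-negative, and $E(\lambda)-E(\eta)$ lies between $e^{-\eta}\log(\eta/\lambda)$ and $\log(\eta/\lambda)$. Furthermore $\log T(\sigma_N)=A(\sigma_N)+B(\sigma_N)$ by \eqref{AB} and Theorem \ref{theo-main}, and Proposition \ref{prop-limit} determines the limit of the term $A(\sigma_N)$. Together with Proposition \ref{prop-asymp} this gives
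\[
\limsup\frac{\log R_N}{\vol(X(N))}\le t^{(2)}_{\widetilde X}.
\]
It also shows that the sequence converges to $t^{(2)}_{\widetilde X}$ if and only if
\begin{equation}\label{small-ev}
\lim_{\eta\to0}\ \limsup_{N}\ \frac1{I_N}\sum_{0<\lambda<\eta}|m_N(\lambda)|\log\frac\eta\lambda=0.
\end{equation}
Theorem \ref{theo-trivial} is proved.

\end{document}
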